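\documentclass[11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist,algorithm}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\offset}{\mathrm{offset}}
\newcommand{\inset}{\mathrm{inset}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\myparagraph}[1]{\medskip\noindent\textbf{#1.}}

\title{Vertex-Minimal Approximation and Deconstruction:\\
A Constant Factor for Terrains and Polygons,\\ a Polynomial Gap for Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well a shape with the fewest vertices within a given tolerance can be approximated. Our main result is a polynomial-time $8$-approximation for partitioning a planar point set into the fewest classes with disjoint convex hulls, where every class must satisfy an arbitrary hereditary condition. It yields constant-factor approximations for fitting a polyhedral terrain to sample points and for separating two point sets by a simple polygon. The polynomial-time ratios known for these problems since the early 1990s are logarithmic. It also applies to the deconstruction of offsets of non-convex polygonal shapes: with an additional tolerance $\delta$, which affects the running time but not the ratio, we find a summand with $O(\OPT)$ vertices. In three dimensions nothing similar is possible. It is NP-hard to approximate the vertex-minimal Hausdorff simplification of a polyhedron with $n$ vertices within a factor of $n^{1/2-\gamma}$, for every $\gamma>0$.
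\end{abstract}

\section{Introduction}

The \emph{$r$-offset} of a set $P$ is its Minkowski sum $\offset(P,r)$ with the closed ball of radius $r$. Given a polygonal shape $Q$, a radius $r$ and a tolerance $\eps$, the \emph{offset-deconstruction problem} of Berberich, Halperin, Kerber and Pogalnikova~\cite{BHKP} asks for a polygonal shape $P$, called a \emph{solution}, whose $r$-offset has Hausdorff distance at most $\eps$ from $Q$. The purpose is to replace a contour made of many tiny segments by a short description, so $P$ should have few vertices. They decide in $O(n\log n)$ time whether a solution exists, and for convex $Q$ they come within one vertex of the minimum. They leave open how to find a near-optimal solution for non-convex $Q$, and what happens in three dimensions.

For $r=0$ this is simplification under the Hausdorff distance, and the obstacle is shared with older approximation problems. It is easy to cover the data by few simple pieces. But the pieces may cross, and every crossing is another vertex. We consider three problems of this kind.

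\begin{compactdesc}
\item[Problem 1: terrain approximation.] Given a finite set $X\subset\R^2$, heights $z\colon X\to\R$ and $\eps\ge0$, find a continuous piecewise-linear function $f$ on a triangulated convex polygon containing $X$, with the fewest vertices, such that $|f-z|\le\eps$ on $X$.
\item[Problem 2: separation.] Given red and blue points in the plane, find a simple polygon with the fewest vertices that has the blue points inside and the red points outside.
\item[Problem 3: vertex-minimal deconstruction.] Given $Q$, $r\ge0$ and $\eps>0$, find a solution with the fewest vertices. As in~\cite{BHKP}, shapes may be disconnected and may have holes.
\end{compactdesc}

Agarwal and Suri~\cite{AS} proved in 1994 that Problem~1 is NP-hard. They reduced it to covering points by disjoint triangles and obtained $O(\OPT\log\OPT)$ vertices in polynomial time. Mitchell~\cite{Mi93} gave a logarithmic ratio for Problem~2. Bandyapadhyay, Bhowmick and Varadarajan~\cite{BBV} reached a constant ratio for Problem~1 in quasi-polynomial time. To our knowledge, no constant ratio in polynomial time was known for either problem. The logarithm comes from cutting an optimal solution recursively along straight lines. Such cuts cannot give a constant, since a binary space partition of $m$ disjoint segments may need $\Omega(m\log m/\log\log m)$ pieces~\cite{To}.

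In space, fitting a minimal polytope between two nested convex polytopes is NP-hard~\cite{DG}, but it admits logarithmic~\cite{MS} and even constant~\cite{BG} ratios. We know of no earlier result that excludes such ratios for general polyhedra.

\myparagraph{Contributions}
We show that any $m$ disjoint segments admit a recursive partition of the plane into polygons with at most $24$ corners in which every segment is crossed \emph{at most once} (Theorem~\ref{thm:structure}). This gives a polynomial-time $8$-approximation for a general partition problem (Theorem~\ref{thm:main}), and constant ratios for Problems~1 and~2.

Problem~3 needs a further idea, because a point of $Q$ can be served by a part of $P$ that is far from it. We prove an uncrossing lemma for offsets. With it we compute a solution for tolerance $\eps+\delta$ that has $O(\OPT)$ vertices, where $\OPT$ refers to tolerance $\eps$ (Theorem~\ref{thm:deconstruct}). The constant is absolute, and the time is polynomial in $n$ and $\operatorname{diam}(Q)/\delta$. We do not achieve $\delta=0$, and the exponents in our running times are large.

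For polyhedra we prove that Problem~3 is NP-hard to approximate within $n^{1/2-\gamma}$, for $r=0$ and for small positive $r$ (Theorem~\ref{thm:hard}). For $r=0$ this holds whether the distance is measured between solids or between their surfaces.

Dynamic programming over polygons with a bounded number of edges is due to Adamaszek and Wiese~\cite{AW}. Routing a cut along objects that are anchored at the boundary appears in the algorithm of Keil et al.\ for outerstring graphs~\cite{KMPV} and in the fences of Mitchell's algorithm for independent rectangles~\cite{Mi21}. What we add is that a segment of any direction becomes such an anchor as soon as it is crossed, and then never has to be crossed again.

\myparagraph{Organization}
Section~\ref{sec:partition} presents the partition algorithm. Section~\ref{sec:terrain} applies it to Problems~1 and~2, and Section~\ref{sec:polygons} to Problem~3. Section~\ref{sec:space} proves the lower bound in space. Section~\ref{sec:open} lists open problems.

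\section{The Partition Algorithm}\label{sec:partition}

We work in the real-RAM model. Two segments \emph{cross} if they are not parallel and share a point interior to both. Let $X$ be a set of $N\ge1$ points in the plane. Let $\A$ be a family of subsets of $X$, called \emph{admissible}, that contains all singletons and is closed under taking subsets. It is given by a membership test.

\begin{definition}
An \emph{admissible partition} is a partition of $X$ into admissible sets, its \emph{classes}, whose convex hulls are pairwise disjoint.
\end{definition}

Rotate the plane so that the points of $X$ have distinct abscissas. For $p,q\in X$, the \emph{spine} of $p$ and $q$ is the segment $pq$, prolonged at both ends by $\eta$ in abscissa; it is horizontal if $p=q$. We take $\eta>0$ smaller than half of every difference of abscissas, and so small that disjoint segments have disjoint spines. Let $B$ be an axis-parallel box with all spines in its interior.

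A \emph{cell} is a simple polygon in $B$ with at most $24$ corners whose edges are alternately vertical and non-vertical. Each edge must lie on $\partial B$, on a spine, or on the vertical line through an endpoint of a spine. There are $O(N^{36})$ cells, and their vertical edges avoid $X$. A cell $C$ with four corners is a trapezoid. We write $X_C$ for the points of $X$ in $C$ that are not on its top edge.

\begin{algorithm}[H]
\caption{\textsc{Partition}$(X,\A)$}\label{alg}
\begin{compactenum}[(1)]
\item Process the cells $C$ by increasing area. Let $\mathrm{sol}(C)$ be the smallest of the following candidates, if there is one:
\begin{compactenum}[(a)]
\item if $C$ is a trapezoid, the partitions of $X_C$ into at most two admissible sets that are strictly separated by a line;
\item the unions $\mathrm{sol}(C_1)\cup\mathrm{sol}(C_2)$, where $C_1,C_2$ are cells with disjoint interiors and union $C$.
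\end{compactenum}
\item Return $\mathrm{sol}(B)$.
\end{compactenum}
\end{algorithm}

\myparagraph{Crossing every segment once}
The analysis rests on the following theorem.

\begin{theorem}\label{thm:structure}
Let $S$ be a set of $m$ pairwise disjoint closed segments in the interior of a box $B$, whose $2m$ endpoints have distinct abscissas. Then $B$ can be split recursively, each time into two simple polygons, such that:
\begin{compactenum}[(a)]
\item every polygon has at most $24$ corners, and its edges are alternately vertical and non-vertical;
\item every edge lies on $\partial B$, on a segment of $S$, or on the vertical line through an endpoint;
\item there are at most $4m+1$ final polygons, and they are trapezoids whose interiors miss $S$.
\end{compactenum}
\end{theorem}

\begin{proof}
All cuts will satisfy (b). Since the segments are disjoint from each other and from $\partial B$, no corner joins two non-vertical edges. So the edges alternate, and the number of corners is even and at least $4$.

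Let $C$ be a current polygon with $t\le24$ corners. A segment of $S$ \emph{floats} if it lies entirely in the interior of $C$. For every other segment, consider the closures of the components of its intersection with the interior of $C$. Such a piece is a \emph{chord} if both of its ends lie on $\partial C$. Otherwise exactly one end, its \emph{root}, lies on $\partial C$, and we call the piece a \emph{tooth}.

\emph{Case 1: there is a chord.} We cut along it. The two parts have at most $t+4$ corners in total, and each has at least $4$. So each has at most $t$.

Assume now that there is no chord. Let $F$ be the interior of $C$ with the teeth removed; floating segments are not removed. The set $F$ is connected. A \emph{fiber} is a maximal open vertical segment in $F$. Each end of a fiber lies on a segment of $S$ or on the top or bottom of $B$. A fiber is a \emph{door} if one of its ends is an endpoint of a segment of $S$.

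\emph{Case 2: there is a door.} Every door extends to a cut of $C$: from each end of the door that is not on $\partial C$, follow the tooth containing that end to its root. The two ends of the door lie on disjoint segments or sides of $B$. Hence we get a simple path with at most four vertices that meets $\partial C$ exactly in its two ends. It splits $C$ into two simple polygons with at most $t+4$ corners each. If $t\le20$, we use any door. For $t\ge22$ we choose the door as follows.

Suppose that a fiber ends at an interior point $z$ of a segment $s$, say from above. Near $z$, the boundary $\partial C$ can only run along $s$ or downwards. So a small open half-disk above $s$ lies in $F$, and the neighboring fibers also end on $s$. It follows that the doors cut $F$ into open trapezoids. Consider the graph whose nodes are these trapezoids and whose edges are the doors. It is connected, and every edge is a bridge, because the cut of a door meets $F$ only in that door. So it is a tree. Its degrees are at most $4$, since a vertical line contains at most one endpoint and hence at most two doors.

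The closure of a trapezoid contains at most six corners of $C$. Indeed, its bottom edge meets $\partial C$ in a connected set, as there is no chord, so it contains at most two corners. The same holds for its top edge. A corner in the relative interior of a vertical side lies on a non-floating segment. That segment does not enter the trapezoid and therefore ends there. This happens at most once per side.

Assign each corner to a trapezoid whose closure contains it. Take a node of the tree all of whose branches carry at most $t/2$ corners. Its heaviest branch carries at least $(t-6)/4\ge4$ corners, and the rest of the tree carries at least $t/2\ge4$. We use the door that leads into this branch. A corner of either part is a vertex of the cut, or a corner of $C$ assigned to a trapezoid of that part. So each part has at most $(t-4)+4=t$ corners.

\emph{Case 3: there is no door.} Then there is no tooth, since the free end of a tooth has doors. By the argument on fibers above, $C$ is a trapezoid. If no segment floats, $C$ is final. Otherwise we cut $C$ into two trapezoids along the vertical line through an endpoint of a floating segment.

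The process terminates because all cuts lie on finitely many lines. It remains to count the final polygons. The vertical part of each cut consists of one or two \emph{walls}. A wall starts at an endpoint, runs up or down, and stops on a segment or on $\partial B$. Each endpoint has at most one wall in each direction. A wall crosses only floating segments, and a segment that has been crossed never floats again. So there are at most $m$ crossings in total.

The trapezoidal map of $S$ has $3m+1$ faces. It contains each wall up to the first segment that the wall meets. Each crossing prolongs a wall through one further face and splits that face in two. All cuts therefore lie in a subdivision of $B$ with at most $4m+1$ faces, and each final polygon contains at least one face.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that $X$ has an admissible partition with $m$ classes. Then Algorithm~\ref{alg} returns one with at most $8m$ classes, using polynomial time and polynomially many membership tests. It also yields pairwise disjoint closed convex polygons with at most five sides, one for each class, that contain their classes in their interiors.
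\end{theorem}

We call these polygons the \emph{containers} of the classes.

\begin{proof}
There are polynomially many cells, and lines split a set of at most $N$ points in $O(N^2)$ ways. This gives the running time.

The output comes from a tiling of $B$ by trapezoids. With their top and vertical sides removed, these are disjoint convex sets that cover $X$. Each class lies in one of them, on one side of a line. Move the at most five bounding lines inwards until they touch the class. This gives pairwise disjoint compact convex sets, so the partition is admissible. Moving the lines slightly outwards gives the containers.

Now take an admissible partition with $m$ classes. For each class, let $S$ contain the spine of its leftmost and rightmost point. Theorem~\ref{thm:structure} applies to $S$, and all its polygons are cells. Let $C$ be a final trapezoid, and let $x\in X_C$ belong to the class $K$. The vertical segment from $x$ to the spine of $K$ lies in the convex hull of $K$. By the choice of $\eta$, it meets no other spine of $S$. So the spine of $K$ supports the top or the bottom edge of $C$.

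Hence $X_C$ meets at most two classes. Its two parts are admissible and strictly separated by a line. The final trapezoids at the left and the right side of $B$ have their top and bottom edges on $\partial B$, so they contain no points. By induction along the recursive partition, $\mathrm{sol}(B)$ has at most $2(4m-1)$ classes.
\end{proof}

\section{Terrains and Separating Polygons}\label{sec:terrain}

The passage between these problems and disjoint covers follows~\cite{AS,Mi93}.

\begin{corollary}
Problems~1 and~2 have polynomial-time constant-factor approximations.
\end{corollary}

\begin{proof}
For Problem~1, call $Y\subseteq X$ admissible if some affine function is within $\eps$ of $z$ on $Y$. This is a linear program. The vertices, open edges and open triangles of an optimal terrain induce an admissible partition with $O(\OPT)$ classes. Theorem~\ref{thm:main} gives $O(\OPT)$ disjoint containers. Triangulate a surrounding box so that all container edges appear. On each container, let $f$ be the affine function of its class. Give the corners of the box arbitrary heights, and interpolate linearly on the other triangles. The result is continuous, fits the data, and has $O(\OPT)$ vertices.

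For Problem~2, call a set admissible if it is monochromatic. Triangulating the inside and the outside of an optimal polygon shows that $O(\OPT)$ classes suffice. Compute the containers, and triangulate their complement in a surrounding box. Draw a spanning tree of the dual graph through centroids and edge midpoints, and attach each blue container to it by one segment. The union of the tree and the blue containers is contractible and avoids the red containers. A thin polygonal neighborhood of it is a separating simple polygon with $O(\OPT)$ vertices.
\end{proof}

Taking the collinear sets as admissible gives ratio $8$ for covering points by disjoint segments. Grelier~\cite{Gr} obtained a logarithmic ratio for covers by non-crossing segments.

\section{Deconstructing Non-Convex Polygons}\label{sec:polygons}

Write $D_r(p)$ for the closed disk of radius $r$ around $p$, and $\inset(Y,r):=\{p\mid D_r(p)\subseteq Y\}$. Scale the plane so that $r+\eps=1$, and put $\Pi:=\inset(\offset(Q,\eps),r)$. As observed in~\cite{BHKP}, it follows from the definitions that $P$ is a solution if and only if
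\begin{equation}\label{eq:solution}
P\subseteq\Pi\qquad\text{and}\qquad Q\subseteq\offset(P,1).
\end{equation}
We assume that a solution exists, and let $\OPT$ be the least number of vertices of a solution.

Let $X\subset Q$ be finite. We call $Y\subseteq X$ admissible if $Y\subseteq\offset(\Delta,1)$ for some triangle $\Delta\subseteq\Pi$, which may degenerate to a segment or a point. Singletons are admissible by~\eqref{eq:solution}. Admissibility is a first-order sentence over the reals with a constant number of variables and constant degree. So it can be tested, and $\Delta$ can be found, in polynomial time~\cite{BPR}. As usual, we allow roots of constant-degree polynomials as real-RAM operations.

\begin{lemma}\label{lem:lower}
$X$ has an admissible partition with $O(\OPT)$ classes.
\end{lemma}

\begin{proof}
Let $P$ be an optimal solution. Its vertices and open edges, its \emph{features}, have a Voronoi diagram of size $O(\OPT)$~\cite{Yap}. Join every point of $\offset(P,1)\setminus P$ to its nearest points in $P$. The maximal such segments end on a Voronoi edge or on the boundary of $\offset(P,1)$. Their ends form $O(\OPT)$ straight, circular or parabolic arcs. Subdivide the arcs so that each subtends an angle less than $\pi$ at any vertex to which it is joined. The segments between one feature and one arc sweep a \emph{piece}, which lies in the $1$-offset of that feature.

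Every piece is convex, unless it lies between an edge and a parabolic arc. In that case the piece across the arc is a convex sector whose apex is the focus. Transfer the region between the arc and its chord from the sector to the piece of the edge. The sector becomes a triangle. The other piece becomes its own convex hull, so it stays in the offset of the edge.

Together with a triangulation of $P$, the pieces partition $\offset(P,1)$ into $O(\OPT)$ disjoint convex sets. These are the vertices, the open straight edges between consecutive vertices, and the open faces, each face taken with its open circular arc if it has one. Each set lies in the $1$-offset of a vertex, an edge or a triangle of $P\subseteq\Pi$. Intersect the sets with $X$.
\end{proof}

\myparagraph{Uncrossing}
The converse is harder. The triangles that serve different classes need not lie in the containers, and they can cross quadratically often. We first thin out the segments that have to be served.

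\begin{lemma}\label{lem:thin}
Given $m$ non-vertical segments with disjoint relative interiors, we can select $O(m)$ subsegments such that on all but finitely many vertical lines:
\begin{compactenum}[(a)]
\item every interval of length $1$ meets at most $22$ selected subsegments;
\item every point of a given segment lies below a selected point, at a distance in $[0,\frac12]$.
\end{compactenum}
\end{lemma}

\begin{proof}
All distances in this proof are vertical. Sweep from left to right. Switch a segment on at the first abscissa just after which it has distance more than $0.1$ from all segments that are on, and leave it on until its right end. Treat simultaneous events one at a time. Keep the parts that are on. Then apply the same procedure to these parts from right to left, and call the result the \emph{net}.

The net has at most $m$ pieces, and every given point is within $0.2$ of it. Consider two pieces whose ranges of abscissas overlap. They are at least $0.1$ apart at the left end of the overlap by the first sweep, and at its right end by the second. As they do not cross, they are at least $0.1$ apart throughout.

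Call a point of a given segment \emph{exposed} if no other segment passes above it within distance $0.1$. The exposed points form at most one interval on the bottom edge of each face of the trapezoidal map. So they form $O(m)$ subsegments, which are also at least $0.1$ apart. We select these and the net, which gives~(a).

For~(b), climb from the given point from segment to segment, in steps of at most $0.1$. Stop at an exposed point, or once the gain in height is at least $0.2$. The gain is at most $0.3$. In the first case we are done. In the second, a net point within $0.2$ of the last point has a gain in $[0,0.5]$.
\end{proof}

\begin{lemma}\label{lem:uncross}
Let $m$ convex polygons be given, with $O(1)$ sides each and with disjoint non-empty interiors. Suppose that each lies in a given rectangle $e+[0,1]\nu$, where $e$ is a segment and $\nu$ is a unit normal of $e$. In polynomial time we can find $O(m)$ points and subsegments of the segments $e$, with $O(m)$ crossings, whose $1$-offsets cover the polygons. Every point of a subsegment is within distance $1$ of the polygon for which it was chosen.
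\end{lemma}

\begin{proof}
\emph{Step 1: selecting sites.} Take $100$ equally spaced unit vectors, and group the polygons by the vector $u$ closest to $\nu$. Then $|\nu-u|<0.04$. Within a group we regard $u$ as pointing upwards. Call $e+\nu$ the \emph{front} of $e$. The part of the rectangle that is not vertically below the front is a triangle inside the unit disk around an endpoint of $e$. We output the endpoints of $e$ and discard this part. The rest of the polygon lies at most $1.01$ below the front.

Cut this rest by vertical lines into $O(1)$ trapezoids or triangles. In each, draw four \emph{rails}: the top edge, and the segments at $\frac34$, $\frac12$ and $\frac14$ of the height. Every point is at most $0.26$ below a rail. No two rails cross, even in different groups, and the rails of one group have disjoint relative interiors.

Apply Lemma~\ref{lem:thin} to the rails of each group. For a selected subsegment $\omega$, let $g\subseteq e$ be such that $g+\nu$ is the part of the front vertically above $\omega$. We call $g$ a \emph{site}. There are $O(m)$ sites. Since $0.26+0.5+1.01<1.8$, the vertical segments
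\[
I(p):=p+\nu-[0,1.8]\,u,\qquad p\in g,
\]
taken over all sites, cover the trapezoids. The finitely many exceptional lines do not matter, because the union of the $I(p)$ is closed. The upper end of $I(p)$ has distance $1$ from $p$, and the lower end has distance at most $0.84$. So $I(p)\subseteq D_1(p)$. In particular, corresponding points of $g$ and $\omega$ are within distance $1$.

By Lemma~\ref{lem:thin}(a), almost every vertical segment of bounded length meets $O(1)$ fronts of sites of its group. These fronts are nearly horizontal. Summing over the groups gives:
\begin{equation}\label{eq:packed}
\text{the fronts of the sites have total length $O(\lambda)$ in any disk of radius $\lambda\le10$.}
\end{equation}

\emph{Step 2: trimming short sites.} A site is \emph{short} if its length is at most $0.01$, and \emph{long} otherwise. Take a grid of side $0.01$, and assign each short site to a square $A$ that contains one of its endpoints. Let $V_A$ be the set of all endpoints of short sites within distance $0.02$ of $A$. Then $\sum_A|V_A|=O(m)$. We output all these points.

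From each site assigned to $A$ we delete the points $p$ with $|p+\nu-v|<1$ for some $v\in V_A$. Since $|p-v|<0.05$, the disk $D_1(v)$ then contains both ends of $I(p)$. So nothing becomes uncovered.

To count the remaining pieces, fix $A$ and a group. The fronts concerned lie above all points of $V_A$, over an interval of abscissas on which the upper unit semicircles around all these points are defined. Any two semicircles cross at most once, so their upper envelope has at most $|V_A|$ arcs there. We delete exactly the points whose front point lies strictly below this envelope. The projections of the fronts have bounded overlap by Lemma~\ref{lem:thin}(a). Hence the fronts meet the envelope $O(|V_A|)$ times. In total $O(m)$ pieces remain. We output them and the long sites.

\emph{Step 3: counting crossings.} By~\eqref{eq:packed}, a disk of radius $5$ meets $O(1)$ long sites. So each short site crosses $O(1)$ long ones.

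If two long sites $g,g'$ cross, their subsegments $\omega,\omega'$ are within distance $2$. These do not cross, so their distance is attained at an endpoint, say of $\omega$. The corresponding endpoint of $g$ is within distance $4$ of $g'$. Each endpoint is charged $O(1)$ times in this way.

Finally, let two short sites $g,g'$ with normals $\nu,\nu'$ cross at an angle $\varphi\in(0,\pi/2]$, in a point $p$ that is deleted from neither. Let $v$ be the endpoint of $g'$ on the side of $g$ to which $\nu$ points, and let $a:=|v-p|>0$. The point $v$ belongs to the set $V_A$ used for $g$. Therefore
\[
1\le|p+\nu-v|^2=1-2a\sin\varphi+a^2 ,
\]
and $g'$ has length at least $a\ge2\sin\varphi$. By symmetry, so has $g$.

Let $g$ be the shorter site, with length $\lambda$ and an endpoint $p_0$. Then $\sin\varphi\le\lambda/2$, so $\nu'$ is within distance $\lambda$ of $\nu$ or of $-\nu$. The front of $g'$ thus has length at least $\lambda$ inside $D_{3\lambda}(p_0+\nu)$ or inside $D_{3\lambda}(p_0-\nu)$. By~\eqref{eq:packed}, there are $O(1)$ such sites $g'$ for each $g$.
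\end{proof}

\begin{theorem}\label{thm:deconstruct}
Let $Q$ be a polygonal shape with $n$ vertices that has a solution with $\OPT$ vertices for $r$ and $\eps$. For any $\delta>0$, a solution for $r$ and $\eps+\delta$ with $O(\OPT)$ vertices can be computed in time polynomial in $n$ and $\operatorname{diam}(Q)/\delta$. The constant in $O(\OPT)$ is absolute.
\end{theorem}

\begin{proof}
Take a grid whose squares have diameter $\delta$, and let $X$ contain a point of $Q$ from each square that meets $Q$. By Lemma~\ref{lem:lower} and Theorem~\ref{thm:main}, we obtain $O(\OPT)$ classes, each with a container $K$ and a triangle $\Delta\subseteq\Pi$.

The set $\offset(\Delta,1)$ consists of $\Delta$, the unit disks around its vertices, and the outward rectangles of height $1$ on its edges. (A segment counts as two edges.) We output the vertices of $\Delta$ and record the intersections of $K$ with the rectangles. For $T:=K\cap\Delta$, we output the \emph{core} $\inset(T,1)$. For every edge of $T$, we record the points of $T$ that are nearest to this edge and within distance $1$ of it. They form a convex polygon inside the inward rectangle on that edge. Polygons without interior can be dropped, since the class lies in the interior of $K$.

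The recorded polygons have disjoint interiors, so Lemma~\ref{lem:uncross} applies. Let $P_0$ be the union of its output, the vertices of the triangles, and the cores. Then $P_0\subseteq\Pi$ and $X\subseteq\offset(P_0,1)$.

The cores are pairwise disjoint, and no output segment meets a core $\inset(T,1)$. Indeed, a segment chosen for the same container lies on $\partial\Delta$ or $\partial T$, and every point of any other segment is within distance $1$ of a point outside $T$. So $P_0$ is a plane complex with $O(\OPT)$ vertices. Its Minkowski sum $P$ with a sufficiently small square is a polygonal shape with $O(\OPT)$ vertices, and $P_0\subseteq P\subseteq\offset(P_0,\delta)$. Hence $\offset(P,r)\subseteq\offset(Q,\eps+\delta)$ and $Q\subseteq\offset(X,\delta)\subseteq\offset(P,r+\eps+\delta)$.
\end{proof}

\section{Deconstructing Polyhedra}\label{sec:space}

A \emph{polyhedral shape} is a compact set in $\R^3$ whose boundary is a finite geometric simplicial complex of triangles. We count the vertices of this complex. The boundary may have any topology, but distinct triangles have disjoint relative interiors. We write $H$ for the Hausdorff distance.

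\begin{theorem}\label{thm:hard}
Let $0<\gamma<\frac12$. Given a polyhedral shape $Q$ with $n$ vertices and $\eps>0$, it is NP-hard to find a polyhedral shape $P$ with $H(P,Q)\le\eps$ and at most $n^{1/2-\gamma}\cdot\OPT$ vertices. It is also NP-hard to find one with at most $\OPT^{2-\gamma}$ vertices. The same holds for the condition $H(\partial P,\partial Q)\le\eps$, and for the condition $H(\offset(P,r),Q)\le\eps$ with $r>0$ part of the input.
\end{theorem}

We reduce from \textsc{Monotone 3-Sat}~\cite{Go}, in which each clause has at most three literals, all positive or all negative. Clauses become long bars in two directions, and variables become heights. A cheap approximation has to run a tilted plate through each bar, at the height of one of its variables. Plates of different directions collide if they choose the same variable.

\myparagraph{The construction}
Let the variables $v$ and the clauses $j$ be numbered within $\{1,\dots,N\}$. For an integer $M\ge2$, put
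\[
W:=1000M^6,\quad \sigma:=\frac1{40NW},\quad c_v:=\frac v{20N},\quad \ell:=(3N+3)W,\quad L:=\frac{100\,\ell^2}\sigma .
\]
For a positive clause $j$, write $u:=y-3jW$. Its \emph{bar} is given by $0\le x\le ML$, $0\le u\le W$ and $|z|\le2.5$. For each of its variables $v$, the \emph{slit} is the interval $|z-c_v-\sigma u|\le\sigma$. Removing the slits from $(-1.2,1.2)$ leaves at most four intervals $(a_i(u),b_i(u))$, numbered from $i=1$ upwards. Their endpoints are affine in $u$, with slope $0$ or $\sigma$. The $i$-th \emph{cavity} is the part of the bar with
\[
5i<x<5i+3,\qquad a_i(u)-1<z<b_i(u)+1 .
\]
For a negative clause, exchange $x$ and $y$.

Take $M$ parallel copies of every bar, shifted sideways by $0,L,\dots,(M-1)L$. Repeat the cavities $M$ times along each copy, also with period $L$. Let $Q$ be the union of all bars, minus the cavities and minus the layer $-0.3<z<-0.2$. It has $n=O(N^2M^2)$ vertices, with coordinates of polynomial length.

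\begin{lemma}\label{lem:yes}
If the formula is satisfiable, there is a shape $P$ with at most $24NM$ vertices such that $H(P,Q)$ and $H(\partial P,\partial Q)$ are both at most $1-\sigma/2$.
\end{lemma}

\begin{proof}
For every bar we take three plates, each a parallelepiped of the full length and width of the bar. The two outer plates occupy $1.6\le|z|\le1.65$ for a positive clause and $1.7\le|z|\le1.75$ for a negative one. The middle plate is $|z-c_v-\sigma u|\le\sigma/2$, where $v$ satisfies the clause. Positive and negative clauses use different variables, and different variables have disjoint ranges of heights. So the plates are disjoint.

Every point of $Q$ is within vertical distance $0.9$ of $\partial P$. The outer plates are within $0.9$ of the faces $z=\pm2.5$. Outside the cavities, a middle plate is within $0.3$ of the face $z=-0.2$. In the $i$-th cavity it satisfies $z\ge b_i+\sigma/2$ or $z\le a_i-\sigma/2$. So it is within $1-\sigma/2$ of the ceiling or the floor of the cavity.
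\end{proof}

\begin{lemma}\label{lem:no}
If a shape $P$ with fewer than $M^2$ vertices has $H(P,Q)\le1$ or $H(\partial P,\partial Q)\le1$, then the formula is satisfiable.
\end{lemma}

\begin{proof}
In both cases $\partial P\subseteq Q_1:=\offset(Q,1)$, and $\partial P$ has fewer than $M^6$ triangles. Consider the $M^2$ open axis-parallel squares of side $L$ centered at the points of $\{0,L,\dots,(M-1)L\}^2$. No vertex of $P$ projects into one of them. Translate its center to the origin. We describe the argument for a positive clause $j$; negative clauses are symmetric.

\emph{Triangles run along the bar.} Let $p$ be a point with $4\le x\le6$ and $0\le u\le W$ in a triangle $\Delta$ of $\partial P$. The segment from $p$ to a vertex of $\Delta$ lies in $Q_1$, and its projection reaches the boundary of the square. It does so where $|x|=L/2$ and $|y|\le\ell$, or where $|y|=L/2$ and $|x|\le\ell$.

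In the first case, $y$ and $z$ change by at most $8\ell^2/L<\sigma$ while $x$ changes by at most $\ell$. We call such a segment \emph{axial}. The second case is impossible: the segment would contain a point with $3\le x\le7$ and $u\in\{-W,2W\}$, which is far from every bar. Since $p$ lies in the convex hull of the three vertices, $\Delta$ contains axial segments from $p$ in both $x$-directions.

\emph{A common cross-section.} Intersect the triangles with the planes $x=5$ and $y=5$, ignoring triangles contained in the respective plane. The sections have fewer than $4M^6$ endpoints. Choose $t\in[100,W-100]$ such that, for every clause, no endpoint in its plane has $|u-t|\le100$. Each endpoint excludes at most one interval of length $200$, so $t$ exists because $800M^6<W-200$.

The point $q$ with $(x,u,z)=(5,t,0)$ lies on the wall of the first cavity. The unit ball around $q$ meets $\partial P$. This is immediate if $H(\partial P,\partial Q)\le1$. If $H(P,Q)\le1$, the ball meets $P$. It is not contained in the interior of $P$, because the points $(x,t,0)$ with $6<x<7$ lie outside $Q_1$.

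Let $\Delta_j$ be a triangle that meets this ball. Following an axial segment, we find a point of $\Delta_j$ with $x=5$, $|u-t|\le2$ and $|z|<1.1$. By the choice of $t$, the section of $\Delta_j$ with $x=5$ extends over all $u$ with $|u-t|\le100$.

\emph{The section lies in a slit.} Consider a point of the section with $|u-t|\le90$. Suppose that $|z|<1.1$ and that $|z-c_v-\sigma u|>4\sigma$ for all variables $v$ of the clause. Then $a_i(u)+3\sigma<z<b_i(u)-3\sigma$ for some $i$. An axial segment leads to a point of $\Delta_j$ with $x=5i+1.5$ and $a_i(u)+\sigma<z<b_i(u)-\sigma$. The unit ball around that point lies in the cavity, which contradicts $\Delta_j\subseteq Q_1$.

So every such point satisfies $|z|\ge1.1$, or $|z-c_v-\sigma u|\le4\sigma$ for a variable $v$ of the clause. These conditions define pairwise disjoint closed sets, and the first fails at one point. By connectedness, a single variable $v(j)$ works for all $|u-t|\le90$.

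\emph{The choices are consistent.} Suppose that $v(j)=v(j')=v$ for a positive clause $j$ and a negative clause $j'$. Write $u=y-3jW$ and $u'=x-3j'W$. The triangle $\Delta_j$ contains axial segments in the positive $x$-direction from the two points of its section with $u=t\pm90$, and it contains their convex hull. Over the square $|u-t|,|u'-t|\le50$, it is therefore the graph of an affine function within $6\sigma$ of $c_v+\sigma u$. Likewise, $\Delta_{j'}$ is the graph of an affine function within $6\sigma$ of $c_v+\sigma u'$.

The difference of these functions is positive at $(u,u')=(t+40,t-40)$ and negative at $(t-40,t+40)$. So the two triangles are distinct and their relative interiors meet, which is impossible. Setting the variables $v(j)$ of the positive clauses to true, and all others to false, satisfies the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $\eps:=1-\sigma/4$, and $r:=\sigma/4$ in the offset version. Since $H(\offset(P,r),P)\le r$, Lemmas~\ref{lem:yes} and~\ref{lem:no} apply to all three versions. Thus $\OPT\le24NM$ if the formula is satisfiable, and $\OPT\ge M^2$ otherwise. Let $M:=N^c$ for an integer $c>2/\gamma$. For large $N$, both $n^{1/2-\gamma}\cdot24NM=O((NM)^{2-2\gamma})$ and $(24NM)^{2-\gamma}$ are smaller than $M^2$. Counting the vertices of the output therefore decides satisfiability.
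\end{proof}

\section{Open Problems}\label{sec:open}

Vertex-minimal approximation admits a constant ratio for terrains and, up to the slack $\delta$, for polygonal shapes. For polyhedra it admits no ratio $n^{1/2-\gamma}$ unless $\mathrm{P}=\mathrm{NP}$. Several questions remain.
\begin{inparaenum}[(i)]
\item Can Theorem~\ref{thm:deconstruct} be obtained with $\delta=0$, or in time polynomial in $\log(1/\delta)$?
\item If the polygons in Theorem~\ref{thm:structure} may have a larger constant number of corners, can the fraction of crossed segments be made arbitrarily small?
\item Is a constant ratio possible in near-quadratic time?
\item Is the exponent $\frac12$ in Theorem~\ref{thm:hard} tight?
\item Our reduction uses a small radius and lets the topology change. Does the lower bound persist for $r>\eps$, or under the Fr\'echet distance?
\end{inparaenum}

\begin{thebibliography}{99}\small
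\bibitem{AW} A.~Adamaszek and A.~Wiese. Approximation schemes for maximum weight independent set of rectangles. In \emph{Proc.\ 54th FOCS}, 2013.
\bibitem{AS} P.~K.~Agarwal and S.~Suri. Surface approximation and geometric partitions. \emph{SIAM J.\ Comput.} 27:1016--1035, 1998. Preliminary version in SODA 1994.
\bibitem{BBV} S.~Bandyapadhyay, S.~Bhowmick and K.~Varadarajan. Approximation schemes for partitioning: convex decomposition and surface approximation. In \emph{Proc.\ 26th SODA}, 2015.
\bibitem{BPR} S.~Basu, R.~Pollack and M.-F.~Roy. \emph{Algorithms in Real Algebraic Geometry}. Second edition, Springer, 2006.
\bibitem{BHKP} E.~Berberich, D.~Halperin, M.~Kerber and R.~Pogalnikova. Deconstructing approximate offsets. arXiv:1109.2158, 2011.
\bibitem{BG} H.~Br\"onnimann and M.~T.~Goodrich. Almost optimal set covers in finite VC-dimension. \emph{Discrete Comput.\ Geom.} 14:463--479, 1995.
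\bibitem{DG} G.~Das and M.~T.~Goodrich. On the complexity of optimization problems for 3-dimensional convex polyhedra and decision trees. \emph{Comput.\ Geom.} 8:123--137, 1997.
\bibitem{Go} E.~M.~Gold. Complexity of automaton identification from given data. \emph{Information and Control} 37:302--320, 1978.
\bibitem{Gr} N.~Grelier. Hardness and approximation of minimum convex partition. In \emph{Proc.\ 38th SoCG}, 2022.
\bibitem{KMPV} J.~M.~Keil, J.~S.~B.~Mitchell, D.~Pradhan and M.~Vatshelle. An algorithm for the maximum weight independent set problem on outerstring graphs. \emph{Comput.\ Geom.} 60:19--25, 2017.
\bibitem{Mi93} J.~S.~B.~Mitchell. Approximation algorithms for geometric separation problems. Technical report, SUNY Stony Brook, 1993.
\bibitem{Mi21} J.~S.~B.~Mitchell. Approximating maximum independent set for rectangles in the plane. In \emph{Proc.\ 62nd FOCS}, 2021.
\bibitem{MS} J.~S.~B.~Mitchell and S.~Suri. Separation and approximation of polyhedral objects. \emph{Comput.\ Geom.} 5:95--114, 1995.
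\bibitem{To} C.~D.~T\'oth. A note on binary plane partitions. \emph{Discrete Comput.\ Geom.} 30:3--16, 2003.
\bibitem{Yap} C.~K.~Yap. An $O(n\log n)$ algorithm for the Voronoi diagram of a set of simple curve segments. \emph{Discrete Comput.\ Geom.} 2:365--393, 1987.
\end{thebibliography}

\end{document}
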